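\documentclass[leqno]{amsart}
\usepackage{amssymb}

\newcommand{\F}{{\mathbb{F}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\bG}{{\mathbf{G}}}
\newcommand{\bH}{{\mathbf{H}}}
\newcommand{\bR}{{\mathbf{R}}}
\newcommand{\bT}{{\mathbf{T}}}
\newcommand{\bU}{{\mathbf{U}}}
\newcommand{\bs}{{\mathbf{s}}}
\newcommand\GL{\operatorname{GL}}
\newcommand\SL{\operatorname{SL}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\supp{\operatorname{supp}}
\newcommand\rk{\operatorname{rk}}
\newcommand\tr{\operatorname{tr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}


\title{On the values of Brauer characters of finite groups of Lie type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite quasi-simple group of Lie type over $\F_q$, other than
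a Suzuki or Ree group, and let $\ell$ be a prime not dividing $q$. We show
that every irreducible $\ell$-Brauer character $\varphi$ of $G$ satisfies
$|\varphi(g)|\leq \varphi(1)^{1-c\log|g^G|/\log|G|}$ for all $\ell$-regular
$g\in G$, where $c>0$ is an absolute constant. For ordinary characters
this is a theorem of Larsen and Tiep. The orthogonality relations on which
their proof rests are replaced here by multiplicities in projective
characters, chiefly degenerate Gelfand--Graev characters. As an
application, we bound the diameters of modular McKay graphs.
\end{abstract}

\maketitle

\pagestyle{myheadings}
\markboth{Values of Brauer characters}{Values of Brauer characters}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction} \label{sec1}

Let $\bG$ be a simple, simply connected algebraic group defined over
$\F_q$, where $q$ is a power of a prime $p$. Let $F$ be the Frobenius map,
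and assume that $G=\bG^F$ is quasi-simple. (The Suzuki and Ree groups are
not of this form, and we do not treat them.) Many questions about $G$ come
down to estimating the ratios $|\chi(g)|/\chi(1)$; see the survey
\cite{Ti}. For ordinary irreducible characters, Gluck \cite{Gl} bounded
these ratios away from $1$. Bounds of the form $|\chi(g)|\leq\chi(1)^\alpha$
were then found for special classes of elements by Bezrukavnikov, Liebeck,
Shalev and Tiep \cite{BLST} and by Guralnick, Larsen and Tiep \cite{GLT1},
\cite{GLT2}. Finally, Larsen and Tiep \cite[Theorem~A]{LT} proved that there
is an absolute constant $c>0$ such that
\begin{equation*}
|\chi(g)|\leq \chi(1)^{1-c\,\log|g^G|/\log|G|}\qquad\mbox{for all $g\in G$},
\tag{$*$}
\end{equation*}
and that this is best possible up to the value of $c$.

Much less is known about the irreducible Brauer characters for a prime
$\ell\neq p$. The only exponential bound we are aware of is in \cite{BLST}.
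It concerns $\GL_n(q)$ and $\SL_n(q)$, requires the centraliser of $g$ to
lie in a proper split Levi subgroup, and involves a factor depending
on~$n$. The proof of ($*$) in \cite{LT} does not carry over. It depends on
the inequality $|\chi(g)|^2\leq|\mathrm{C}_G(g)|$ and on the fact that
$\chi(g)\chi(h)/\chi(1)$ is the average of $\chi(gh^x)$ over $x\in G$.
Both come from the orthogonality relations, which fail for Brauer
characters.

In this paper we show that ($*$) holds for all irreducible $\ell$-Brauer
characters and all $\ell$-regular elements; see Theorem~\ref{main}. There is
no restriction on $p$, on $q$, on the rank, or on the prime $\ell\neq p$.
For $\ell\nmid|G|$ we obtain a new proof of the theorem of Larsen and Tiep
for the groups considered here. The condition $\ell\neq p$ is necessary, as
the natural module of $\SL_n(3)$ and the element
$\operatorname{diag}(-1,-1,1,\ldots,1)$ show.

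Our use of Gelfand--Graev multiplicities has a precedent in the method by which Geck and H\'ezard \cite[\S4]{GH}
prove Kawanaka's conjecture. They study a class function through its scalar
products with generalized Gelfand--Graev characters \cite{Ka}. Knowing one
weighted sum of these scalar products is enough to control each of them,
because they are non-negative, and a unitriangular matrix of scalar
products can then be inverted. Now the test characters are projective for
every $\ell\neq p$, so the non-negativity persists for Brauer characters.
In Section~\ref{sec4} we compare two weighted sums of degenerate
Gelfand--Graev multiplicities, and deduce that large unipotent subgroups of
a classical group fix only a very small part of a simple module. In
Section~\ref{sec3} we bound the values at regular semisimple elements by
inverting another unitriangular system of projective characters. The
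existence of that system is a recent theorem of Eteve \cite{Et2} and Zhu
\cite{Zhu}.

The two estimates are combined in Section~\ref{sec5}, using the elementary
inequalities of Section~\ref{sec2}. We borrow several further ideas.
Restriction to $\langle g\rangle R$, with $R$ a unipotent radical, goes back
to Gluck, and the passage to tensor powers is used in \cite{GLT1},
\cite{GLT2}. The rank of a weight is Howe's invariant; see \cite{GuHo}. The
recursion in Lemma~\ref{sums} is that of Bernstein--Zelevinsky derivatives
\cite{BZ}, which was applied to modular representations of $\GL_n(q)$ in
\cite{BDK}. As an application, Corollary~\ref{mckay} gives a modular
version of the bound for diameters of McKay graphs which was conjectured in
\cite{LST} and proved for ordinary characters in \cite{LT}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Fixed points and commutators} \label{sec2}

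We keep the notation of the introduction. Let $k$ be an algebraically closed
field of characteristic $\ell\neq p$. All modules are finite-dimensional.
Let $M$ be a non-zero $kG$-module with Brauer character $\varphi_M$. For an
$\ell$-regular element $g$ and a subgroup $K\leq G$, we set
\[ r_M(g)=\frac{\varphi_M(g)}{\dim M}\qquad\mbox{and}\qquad
\delta_M(K)=\frac{\dim M^K}{\dim M}.\]
A $p$-subgroup $K$ acts semisimply, and $\delta_M(K)$ is then the average of
$r_M$ over $K$. If $K$ is also abelian, we call its linear characters
{\em weights} and write $M=\bigoplus_\xi M_\xi$ for the decomposition into
weight spaces. We put $[g,x]=g^{-1}x^{-1}gx$.

\begin{lem} \label{comm} Let $g\in G$ be $\ell$-regular and let $R$ be a
$p$-subgroup normalised by $g$. Then
\[ |r_M(g)|^2\leq \frac{1}{|R|}\sum_{x\in R} r_M([g,x]).\]
If $x\mapsto[g,x]$ is a homomorphism with image $Y$, then the right-hand
side is $\delta_M(Y)$.
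\end{lem}

\begin{proof} The group $\langle g\rangle R$ has order prime to $\ell$, so
the restriction of $\varphi_M$ to it is the character of a unitary
representation $\pi$. Let $T$ be the average of $\pi(x^{-1}gx)$ over
$x\in R$. This is the orthogonal projection of $\pi(g)$ onto the commutant
of $\pi(R)$, and $\tr T=\varphi_M(g)$. By the Cauchy--Schwarz inequality,
\[ |\tr T|^2\leq \dim M\cdot\tr(T^*T)=\dim M\cdot\tr(\pi(g)^{-1}T),\]
which is the assertion.
\end{proof}

The next two lemmas are finite analogues of the argument of Howe and Moore
\cite{HM} for the decay of matrix coefficients.

\begin{lem} \label{mautner} Let $R^+,R^-$ be $p$-subgroups which generate
$G$, and let $S$ be a subgroup normalising both. Assume that each $R^\pm$ has
an $S$-stable series of normal subgroups with abelian factors, such that
every non-trivial character of a factor has at least $\nu$ conjugates under
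$S$. Then $\delta_V(S)\leq 2/\nu$ for every non-trivial simple $kG$-module
$V$.
\end{lem}

\begin{proof} Let $R^+=R_1\supseteq R_2\supseteq\cdots$ be the series. We
have $V^{R_{i+1}}=V^{R_i}\oplus V_i$, where $V_i$ is the sum of the
non-trivial weight spaces of $R_i/R_{i+1}$. An $S$-fixed vector in $V_i$ is
determined by one component in each $S$-orbit of weights, so
$\dim V_i^S\leq(\dim V_i)/\nu$. Hence $V^S\cap V^{R^+}$ has codimension at
most $(\dim V)/\nu$ in $V^S$. The same holds for $R^-$, and $V^G=0$.
\end{proof}

\begin{lem} \label{sl2} There is an absolute constant $C$ with the following
property. If $K\leq G$ is a homomorphic image of $\SL_2(r)$, where $r$ is a
power of $p$, and $X$ is a Sylow $p$-subgroup of $K$, then
$\delta_M(X)\leq\delta_M(K)+C/r$.
\end{lem}

\begin{proof} We may assume that $r>9$. Let $Y$ be a non-trivial simple
$kK$-module. Then $\dim Y\geq(r-1)/2$. We have $\dim Y^X\leq 2$, because this
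holds for the ordinary irreducible representations. By \cite{GT},
$\dim H^1(K,Y)$ is at most an absolute constant $h$. Suppose that $M|_K$ has
$a$ trivial and $b$ non-trivial composition factors. The function
$\dim H^0-\dim H^1$ is superadditive on short exact sequences, and
$H^1(K,k)=0$. Hence $\dim M^K\geq a-hb$, while $\dim M^X\leq a+2b$. It
remains to note that $b\leq 2\dim M/(r-1)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Regular semisimple elements} \label{sec3}

Lemma~\ref{comm} is of no use for an element which normalises no
non-trivial $p$-subgroup. Such elements are regular semisimple, and we treat
them by Deligne--Lusztig theory \cite{DL}.

Let $\bH$ be any connected reductive group over $\F_q$. Fix an $F$-stable
maximal torus in an $F$-stable Borel subgroup, with cocharacter group $Y$
and Weyl group $W$. For $w\in W$, let $\bT_w$ be a maximal torus of type $w$.
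As usual, the characters of $\bT_w^F$ are identified with the characters
$\theta$ of $Y$ such that $\theta\circ wF=\theta$. If such a $\theta$ has
order prime to $\ell$, we set
\[ R(w,\theta)=(-1)^{l(w)}\sum_{\theta'}R_{\bT_w}^{\bH}(\theta\theta'),\]
where $\theta'$ runs over the characters of $\bT_w^F$ of $\ell$-power order.

Let $\bs=(s_1,\ldots,s_l)$ be a sequence of simple reflections with product
$w$, not necessarily reduced, and let $\alpha_i^\vee$ be the coroot of
$s_i$. Put
\[ J(\bs,\theta)=\{i\mid\theta(s_1\cdots s_{i-1}(\alpha_i^\vee))=1\}.\]
For $I\subseteq J(\bs,\theta)$, let $\bs_I$ be obtained by omitting the terms
indexed by $I$, and let $w_I$ be its product. The reflection in a coroot on
which $\theta$ is trivial fixes $\theta$. Hence $\theta\circ w_IF=\theta$ and
$J(\bs_I,\theta)=J(\bs,\theta)\setminus I$.

\begin{thm}[Eteve \protect{\cite{Et2}}, Zhu \protect{\cite{Zhu}}]
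\label{tilt} The virtual character
\[ P(\bs,\theta)=\sum_{I\subseteq J(\bs,\theta)}R(w_I,\theta)\]
of $\bH^F$ is afforded by a projective $\overline{\Z}_\ell\bH^F$-module.
\end{thm}

\begin{proof} This is the projectivity of tilting representations
\cite[\S1.2.2]{Et2}, applied to a Bott--Samelson object. We recall the
translation. In the free monodromic Hecke category, each simple reflection
$s$ and each monodromy give a tilting object. Its standard filtration
consists of $\Delta_s$ and $\Delta_1$ if the monodromy is trivial on the
coroot of $s$, and of $\Delta_s$ alone otherwise. Convolution preserves
tilting objects, and $[\Delta_v][\Delta_{v'}]=[\Delta_{vv'}]$ in the
Grothendieck group when the monodromies match; see \cite{BY}, \cite{Go},
\cite{Et1}. So the convolution along $\bs$ is a tilting object of class
$\sum_I[\Delta_{w_I}]$. The triangulated functor
$\mathrm{ch}\circ\mathfrak{p}_![\dim\bT_w]$ of \cite{Et2} sends tilting
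objects to projective modules. It sends $\Delta_v$ to the summand of the
shifted cohomology complex of the Deligne--Lusztig variety of $v$ which is
cut out by the $\ell$-block of $\theta$, and that summand has character
$R(v,\theta)$.
\end{proof}

\begin{prop} \label{regss} Let $t\in\bT_w^F$ be $\ell$-regular with
$\mathrm{C}_{\bH}(t)^\circ=\bT_w$. Then every irreducible Brauer character
$\varphi$ of $\bH^F$ satisfies
\[ |\varphi(t)|\leq 3^{l(w)}\,|W|^{3/2}.\]
\end{prop}

\begin{proof} Extend $\varphi$ by zero to a class function on $\bH^F$. By
\cite[7.6]{DL}, we have
$\varphi(t)=\sum_\theta\langle\varphi,R_{\bT_w}^{\bH}(\theta)\rangle\theta(t)$.
Since $\theta(t)$ depends only on the $\ell'$-part of $\theta$, it follows
that
\[ |\varphi(t)|\leq\sum_\theta|\langle\varphi,R(w,\theta)\rangle|,\]
where $\theta$ now runs over characters of order prime to $\ell$. Let $\bs$
be a reduced expression of $w$. The system in Theorem~\ref{tilt} is
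unitriangular, and M\"obius inversion gives
\[ R(w,\theta)=\sum_{I\subseteq J(\bs,\theta)}(-1)^{|I|}P(\bs_I,\theta).\]
Choose an ordinary irreducible character $\chi$ whose reduction contains
$\varphi$. For every projective character $P$ we have
$0\leq\langle\varphi,P\rangle\leq\langle\chi,P\rangle$. Therefore
\[ |\langle\varphi,R(w,\theta)\rangle|\leq
\sum_{I\subseteq I'\subseteq J(\bs,\theta)}
|\langle\chi,R(w_{I'},\theta)\rangle|.\]
There are $3^{l(w)}$ pairs $I\subseteq I'\subseteq\{1,\ldots,l(w)\}$. For
each $v\in W$, the character $\chi$ occurs in $R_{\bT_v}^{\bH}(\theta)$ for
at most $|W|$ characters $\theta$, and the multiplicities have absolute value
at most $|W|^{1/2}$; see \cite[6.3, 6.8]{DL}. Summing over $\theta$ gives the
result.
\end{proof}

This is enough to deal with groups of bounded rank.

\begin{cor} \label{bounded} There are constants $C,c>0$, depending only on
the rank of $\bG$, such that $|r_V(g)|\leq Cq^{-c}$ for every non-trivial
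simple $kG$-module $V$ and every non-central $\ell$-regular $g\in G$.
\end{cor}

\begin{proof} All implied constants depend only on the rank. Let $\bT$ be an
$F$-stable maximal torus in an $F$-stable Borel subgroup with unipotent
radical $\bU$. The centre of $\bU$ is the product of one or two root
subgroups, and the second case occurs only for split groups. Let $\gamma$ be
one of these roots and $X_\gamma\cong\F_q$ the group of rational points of
its root subgroup.

The group $\langle X_\gamma,X_{-\gamma}\rangle\cong\SL_2(q)$ contains
$S=\gamma^\vee(\F_q^\times)$. The cocharacter $\gamma^\vee$ defines two
opposite parabolic subgroups. Their unipotent radicals generate $G$, and they
are filtered by $\F_q$-spaces on which $\gamma^\vee(t)$ acts as a scalar
$t^{\pm i}$ with $1\leq i\leq 3$. So Lemmas~\ref{mautner} and~\ref{sl2} give
$\delta_V(X_\gamma)=O(q^{-1})$.

Now let $1\neq u\in\mathrm{Z}(\bU)^F$, and choose $\gamma$ such that $u$ has a
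non-trivial component in $X_\gamma$. The torus $\bT^F$ acts on
$\mathrm{Z}(\bU)^F\cong\F_q^e$, where $e\leq 2$, through a subgroup of bounded
index in $(\F_q^\times)^e$. If a weight $\xi$ is non-trivial on $X_\gamma$,
then the average of $\xi(u^t)$ over $t\in\bT^F$ is $O(q^{-1/2})$, by the
estimate for Gauss sums. Hence
$|r_V(u)|\leq\delta_V(X_\gamma)+O(q^{-1/2})=O(q^{-1/2})$.

Next, let $\bR$ be the unipotent radical of an $F$-stable parabolic subgroup,
and suppose that $g\in G$ normalises $\bR$ but does not centralise it. Then
$\mathrm{C}_{\bR}(g)$ is a proper subvariety of bounded degree. So
$[g,x]=1$ only for a proportion $O(q^{-1})$ of the elements $x\in\bR^F$, and
Lemma~\ref{comm} gives
\begin{equation} \label{step}
|r_V(g)|^2\leq O(q^{-1})+\max\{|r_V([g,x])|\mid x\in\bR^F,\ [g,x]\neq 1\}.
\end{equation}
Taking $\bR=\bU$ and using descending induction along the lower central
series of $\bU$, we obtain the assertion for all unipotent $g\neq 1$.

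Finally, let $g$ be arbitrary. If $g$ is regular semisimple, we apply
Proposition~\ref{regss} and the bound $\dim V\geq cq$ from \cite{LS}.
Otherwise $g$ centralises a non-trivial unipotent element of $G$. By the
Borel--Tits theorem, it then lies in a proper $F$-stable parabolic subgroup,
with unipotent radical $\bR$ say. If $g$ centralises $\bR$, then $g$ is the
product of a central and a unipotent element. If not, we use \eqref{step}
once more.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Degenerate Gelfand--Graev representations} \label{sec4}

We now turn to groups of large rank. Thus $G$ is one of $\SL_n(q)$,
$\mathrm{SU}_n(q)$, $\mathrm{Sp}_n(q)$, $\mathrm{Spin}_n^\pm(q)$, where $n$ is
even for an orthogonal group in characteristic~$2$. We refer to $\SL_n(q)$ as
the {\em linear case}. Let $E$ be the natural module, of dimension $n$ over
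$\F_Q$, where $Q=q^2$ in the unitary case and $Q=q$ otherwise. We assume that
$n$ exceeds a suitable absolute constant. The letters $c,C$ denote positive
absolute constants, which may change from one occurrence to the next. We fix
a non-trivial additive character $\psi$ of $\F_Q$.

Unipotent subgroups of a spin group are identified with their images in
$\GL(E)$. By Witt's theorem, every isometry between non-degenerate subspaces
of codimension at least $6$ is induced by an element of $G$. In the linear
case, the same holds for isomorphisms between proper subspaces. We use this
without further comment.

Suppose that $G$ is not linear. If $x,y$ span a totally singular subspace,
let $x\cdot y$ be the isometry $v\mapsto v+(v,x)y\mp(v,y)x$, with the plus
sign in the symplectic case only. If $A_1\oplus A_2$ is totally singular,
then the elements $x\cdot y$ with $x\in A_1$ and $y\in A_2$ generate a group
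which we call a {\em block} of size $\dim A_1\times\dim A_2$. In the linear
case, we take $x\in E$ and $y\in E^*$ with $y(x)=0$, and let $x\cdot y$ be
the map $v\mapsto v+y(v)x$. A block is then defined by subspaces
$A_1\subseteq E$ and $A_2\subseteq E^*$ which annihilate each other.

In all cases, a block of size $a\times b$ is isomorphic to the additive group
of $a\times b$ matrices. So its elements and its weights have a {\em rank}.
If $a+b\leq n/2-3$, then all blocks of this size are conjugate, and the
normaliser of such a block induces the action of $\GL_a(Q)\times\GL_b(Q)$ on
it. We shall also use that a random $b\times b$ matrix has rank at most $b/2$
with probability at most $4Q^{-b^2/4}$.

Until further notice, assume that $G$ is not linear. For a totally singular
subspace $A$, let $Z(A)$ be the abelian $p$-group of isometries which are
trivial on $A^\perp$. It is generated by the elements $x\cdot y$ with
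$x,y\in A$, except in the symplectic case in characteristic~$2$, where these
generate the subgroup of alternating matrices.

Let $\dim A=m\leq n/2-3$, and choose hyperbolic pairs $(e_i,f_i)$ such that
$e_1,\ldots,e_m$ is a basis of $A$. Let $U(A)$ be the product of $Z(A)$ and
the upper unitriangular subgroup of $\GL(A)$. For
$I\subseteq\{1,\ldots,m-1\}$, let $\psi_I$ be the character of $U(A)$ which is
trivial on $Z(A)$ and sends a unitriangular matrix $u$ to
$\psi(\sum_{i\in I}u_{i,i+1})$. For a $kG$-module $M$, let $\mu_I$ be the
multiplicity of $\psi_I$ in $M$.

The gaps between consecutive elements of $\{0,\ldots,m\}\setminus I$ form a
partition $\lambda(I)$ of $m$. Inducing $\psi_I$ from the unitriangular group
to $\GL(A)$ gives the Harish-Chandra induction of the Gelfand--Graev
character of a Levi subgroup of type $\lambda(I)$. As this does not depend on
the choice of a parabolic subgroup, {\em $\mu_I$ depends only on
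$\lambda(I)$}. We set
\[ w_I=\prod_{i\in I}(Q^{m-i}-1)\qquad\mbox{and}\qquad
w_I'=\prod_{i\in I}(Q^{m-i-1}+1).\]

\begin{lem} \label{sums} We have
\[ \dim M^{Z(A)}=\sum_I w_I\,\mu_I\qquad\mbox{and}\qquad
\dim M\geq\sum_I w_Iw_I'\,\mu_I.\]
Consequently, if $m\geq 20$, then $w_I\,\mu_I\leq Q^{-|I|m/5}\dim M$ for
all $I$.
\end{lem}

\begin{proof} Let $C_i\cong\F_Q^{m-i}$ be the $i$th row of the unitriangular
group. Decompose $M^{Z(A)}$ into weight spaces for $C_1$. The $Q^{m-1}-1$
non-trivial weights are conjugate under $\GL(\langle e_2,\ldots,e_m\rangle)$
to $u\mapsto\psi(u_{12})$. Both this weight and the trivial one are fixed by
$C_2\rtimes\GL(\langle e_3,\ldots,e_m\rangle)$. So we can repeat the
procedure with $C_2,C_3,\ldots$ inside these two weight spaces, and we obtain
the equality.

For the inequality, let $H_i$ be spanned by the $e_t,f_t$ with $t>i$. Replace
$C_i$ by the unipotent radical $\tilde{C}_i$ of the stabiliser of $e_i$ in the
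isometry group of $H_{i-1}$. The product of these groups is $U(A)$. The
characters of $\tilde{C}_i/Z(\langle e_i\rangle)\cong H_i$ correspond to the
vectors of $H_i$, and $u\mapsto\psi(u_{i,i+1})$ corresponds to a multiple of
$e_{i+1}$. The non-zero singular vectors of $H_i$ form one orbit under the
isometry group, of length at least $(Q^{m-i}-1)(Q^{m-i-1}+1)$. The stabiliser
of $e_{i+1}$ contains $\tilde{C}_{i+1}$ and the isometry group of $H_{i+1}$.
We now run the same recursion on $M$, keeping at each step only this orbit
and the trivial character.

Finally, let $I^*$ be the subset obtained from $I$ by arranging the parts of
$\lambda(I)$ in decreasing order. Its $t$th smallest element is at most
$2t-1$, and at most the $t$th smallest element of $I$. Hence
$w_I\leq w_{I^*}$ and
\[ \log_Q w'_{I^*}\geq\sum_{t=1}^{|I|}\max(m-2t,0)\geq|I|m/5.\]
Since $\mu_I=\mu_{I^*}$, and all terms in the second sum are non-negative,
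the last assertion follows.
\end{proof}

Lemma~\ref{sums} controls the terms with $|I|$ large. The simplicity of the
module is needed for the others. From now on, the linear case is allowed
again.

\begin{prop} \label{siegel} Let $h\geq 3$ and $m=\lfloor n/2\rfloor-h\geq n/3$.
Let $Z=Z(A)$ with $\dim A=m$ or, in the linear case, let $Z$ be a block of
size $m\times m$. Then, for every simple $kG$-module $V$ and every integer
$\rho$ with $1\leq\rho\leq m/100$, we have
\[ \delta_V(Z)\leq 2Q^{-\rho m/6}+\frac{Q^{C(\rho+h)n}}{\dim V}.\]
\end{prop}

\begin{proof} Assume first that $G$ is not linear. There are at most $m^r$
subsets $I$ of size $r$. So, by Lemma~\ref{sums}, the terms with
$|I|\geq\rho$ contribute at most $Q^{-\rho m/6}\dim V$ to $\dim V^Z$. If
$|I|<\rho$, then $\psi_{I^*}$ is trivial on $U(A')$, where
$A'=\langle e_{2\rho+1},\ldots,e_m\rangle$. Moreover, $w_I\leq Q^{\rho m}$.
Hence
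\begin{equation} \label{red}
\dim V^Z\leq Q^{-\rho m/6}\dim V+Q^{2\rho m}\dim V^{U(A')}.
\end{equation}
Let $m'=m-2\rho$ and $\sigma=20\rho$. For $0\leq t\leq\sigma$, let $\nu_t$ be
the multiplicity attached to $A'$ and the partition $(2^t,1^{m'-2t})$. Thus
$\nu_0=\dim V^{U(A')}$. Let $A_t$ be spanned by the last $m'-2t$ basis vectors
of $A'$, and put $S_t=\SL(A_t)Z(A_t)$. We claim that
\begin{equation} \label{chain}
\nu_t\leq\dim V^{S_t}+mQ\,\nu_{t+1}\qquad\mbox{for $t<\sigma$}.
\end{equation}
Indeed, let $Y\subseteq V^{Z(A')}$ be the subspace on which the first $2t$
rows of the unitriangular group of $A'$ act through
$\psi_{\{1,3,\ldots,2t-1\}}$. It is stable under $\SL(A_t)$, and
$\nu_t=\dim Y^U$, where $U$ is the unitriangular subgroup of $\SL(A_t)$. For a
simple root $\alpha$ of $\SL(A_t)$, let $Y_\alpha\subseteq Y$ be the fixed
space of the unipotent radical of the corresponding minimal parabolic
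subgroup. Then $Y_\alpha$ is a module for
$\langle X_\alpha,X_{-\alpha}\rangle$, and $Y^U=Y_\alpha^{X_\alpha}$. Each
non-trivial character of $X_\alpha$ has multiplicity $\nu_{t+1}$ in
$Y_\alpha$. So the fixed space of $X_\alpha$, and hence also that of
$X_{-\alpha}$, has codimension $(Q-1)\nu_{t+1}$ in $Y_\alpha$. Intersecting
over all $\alpha$, we find a subspace of codimension at most $mQ\nu_{t+1}$ in
$Y^U$ which is fixed by $S_t$. This proves \eqref{chain}.

Suppose that $V^{S_\sigma}=0$. Then $V^{S_t}=0$ for all $t\leq\sigma$. By
\eqref{chain} and Lemma~\ref{sums},
\[ \nu_0\leq(mQ)^\sigma\nu_\sigma\leq(mQ)^\sigma Q^{-\sigma m'/5}\dim V
\leq Q^{-3\rho m}\dim V,\]
and the assertion follows from \eqref{red}.

Suppose now that $V^{S_\sigma}\neq 0$. Being simple, $V$ is a quotient of the
permutation module on $G/S_\sigma$. So $\nu_0$ is at most the number of orbits
of the $p$-group $U(A')$ on $G/S_\sigma$. Let $P$ be the stabiliser of
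$A_\sigma$, and let $U_0\supseteq U(A')$ be a Sylow $p$-subgroup of $G$. Since
$n-2\dim A_\sigma\leq C(\rho+h)$, both $|P:S_\sigma|$ and $|U_0:U(A')|$ are at
most $Q^{C(\rho+h)n}$. By the Bruhat decomposition, $U_0$ has at most $2^n$
orbits on $G/P$. Hence $\nu_0\leq Q^{C(\rho+h)n}$, and again the assertion
follows from \eqref{red}.

In the linear case, we regard $Z$ as the unipotent radical of a parabolic
subgroup of $\GL_{2m}(Q)$ with Levi complement $\GL_m(Q)\times\GL_m(Q)$. We
define $\mu_I$ for $I\subseteq\{1,\ldots,2m-1\}$, using the unitriangular
subgroup of $\GL_{2m}(Q)$. The first recursion in Lemma~\ref{sums} gives
\[ \dim V=\sum_I\mu_I\prod_{i\in I}(Q^{2m-i}-1),\qquad
\dim V^Z=\sum_{I_1,I_2}w_{I_1}w_{I_2}\,\mu_{I_1\cup(m+I_2)},\]
where $I_1,I_2\subseteq\{1,\ldots,m-1\}$. A term of the second sum does not
change when $I_1$ and $I_2$ are exchanged, and it is at most $Q^{-m|I_1|}$
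times the corresponding term of the first sum. So it is at most
$Q^{-m(|I_1|+|I_2|)/2}\dim V$. This yields \eqref{red}, where now $A'$ is
spanned by the last $2m-2\rho$ basis vectors and $U(A')$ is its unitriangular
group. The proof of \eqref{chain} applies with $S_t=\SL(A_t)$ and with $2mQ$
in place of $mQ$. The first sum shows that $\nu_\sigma\leq Q^{-\sigma m}\dim V$,
which settles the case $V^{S_\sigma}=0$. If $V^{S_\sigma}\neq 0$, then
$\nu_0\leq\dim V\leq|G:S_\sigma|\leq Q^{C(\rho+h)n}$.
\end{proof}

\begin{thm} \label{block} Let $N$ be a block of size $a\times a$, where
$n/500\leq a\leq n/100$. Then $\delta_V(N)\leq(\dim V)^{-c}$ for every
non-trivial simple $kG$-module $V$.
\end{thm}

\begin{proof} Write $\dim V=Q^{jn}$, so that $0<j\leq n$. Let $\eta>0$ be a
small absolute constant, to be chosen below.

{\em Case 1: $j\geq 8\eta^{-2}$.} Put $h=\lfloor\eta^2j\rfloor$ and
$\rho=\lfloor\eta j\rfloor$. Let $A$ be totally singular of dimension
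$\lfloor n/2\rfloor-3$, and let $Z=Z(A)$. Each weight $\xi$ of $Z$ defines a
bilinear or sesquilinear form $\beta$ on $A$ by
$\xi(x\cdot y)=\psi(\beta(x,y))$. In the linear case, we take for $Z$ a square
block of the same size, and $\beta$ is a pairing between its two defining
subspaces. We write $\rk\xi$ for the rank of $\beta$.

If $\rk\xi\leq h-4$, then $\xi$ is trivial on a subgroup $Z_0\leq Z$ of the
kind considered in Proposition~\ref{siegel}, with $m=\lfloor n/2\rfloor-h$.
Indeed, we can pass to the radical of $\beta$. In the symplectic case in
characteristic~$2$, we pass to a hyperplane of the radical on which $\xi$
kills the diagonal entries as well. There are at most $Q^{hn}$ such subgroups
$Z_0$. Hence
\[ \sum_{\rk\xi\leq h-4}\frac{\dim V_\xi}{\dim V}\leq
Q^{hn}\bigl(2Q^{-\rho n/18}+Q^{C(\rho+h)n-jn}\bigr).\]
We choose $\eta$ so small that Proposition~\ref{siegel} applies and the
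right-hand side is at most $Q^{-cjn}$.

Now choose vectors $x_1,\ldots,x_a,y_1,\ldots,y_a$ uniformly at random in $A$
(or in the two defining subspaces). With probability at least $1/2$ they are
linearly independent, and then they define a conjugate of $N$ inside $Z$. If
$\rk\xi=R$, the probability that all $\beta(x_i,y_{i'})$ vanish is
\[ Q^{-a^2}\sum_{D}\mathbb{E}\,\psi\Bigl(\sum_{i,i'}D_{ii'}\,
\beta(x_i,y_{i'})\Bigr)=Q^{-a^2}\sum_D Q^{-R\,\rk D}
\leq Q^{-Ra/2}+4Q^{-a^2/4},\]
where $D$ runs over all $a\times a$ matrices. It follows that
\[ \delta_V(N)\leq Q^{-cjn}+2Q^{-(h-4)a/2}+8Q^{-a^2/4}\leq Q^{-cjn}.\]

{\em Case 2: $j<8\eta^{-2}$.} It suffices to show that
$\delta_V(N)\leq Q^{-cn}$. We may take $N=\Hom(A_2,A_1)$ inside
$\SL(A_1\oplus A_2)$, where $A_1,A_2$ have dimension $a$ and, if $G$ is not
linear, their sum is totally singular. Identify $A_1$ and $A_2$ with
$\F_{Q^a}$. Then $N$ contains a Sylow $p$-subgroup $X$ of $K=\SL_2(Q^a)$. Let
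$S\cong\F_{Q^a}^\times$ be the diagonal subgroup of $K$.

Write $E=E^+\oplus E^0\oplus E^-$, where $S$ acts trivially on $E^0$ and the
eigenvalues of $t\in S$ on $E^\pm$ have the form $t^{\pm q^i}$. This grading
defines opposite parabolic subgroups, whose unipotent radicals $R^\pm$
generate $G$. Each $R^\pm$ has two elementary abelian layers. The eigenvalues
of $t$ on these layers are Galois conjugates of $t^{\pm 1}$ or of
$t^{\pm(1+q^i)}$ for various $i$. So, if $t$ fixes a non-trivial character of
a layer, then $t=1$ or $t^{q^i}=t^{-1}$ for some $i$. In that case $t=\pm 1$,
or $t$ has norm $1$ over the subfield of index $2$ in $\F_q(t)$. Thus $t$ has
order at most $Q^{a/2}+1$. As $S$ is cyclic, Lemma~\ref{mautner} applies with
$\nu=Q^{a/2}-1$. Together with Lemma~\ref{sl2}, it gives
\[ \delta_V(N)\leq\delta_V(X)\leq\delta_V(S)+CQ^{-a}\leq Q^{-cn}.\qedhere\]
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
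\section{The character bound} \label{sec5}

We continue with the assumptions of Section~\ref{sec4}. For $g\in G$, let
$\supp(g)$ be the codimension of the largest eigenspace of $g$ on
$E\otimes\overline{\F}_p$. Let $V$ be a non-trivial simple $kG$-module, with
$\dim V=Q^{jn}$. We set
\[ M=V^{\otimes e},\qquad e=\lceil n/j\rceil,\qquad b=\lfloor n/200\rfloor.\]
Then $r_M=r_V^e$. The advantage of $M$ is that its behaviour on blocks no
longer depends on $j$.

\begin{lem} \label{spread} Let $N$ be a block of size $b\times b$. There is an
absolute constant $\gamma\in(0,1)$ such that the following hold.
\begin{itemize}
\item[(a)] We have $\dim M_\xi\leq Q^{-\gamma n^2}\dim M$ for every weight
$\xi$ of $N$.
\item[(b)] The spaces $M_\xi$ with $\rk\xi\leq\gamma n/4$ have total dimension
at most $Q^{-\gamma n^2/2}\dim M$.
\item[(c)] If $N'$ is a block of size $t\times b$ with $1\leq t\leq b$, then
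$\delta_M(N')\leq Q^{-\gamma tn/8}$.
\end{itemize}
\end{lem}

\begin{proof} We may take $N=\Hom(A_2,A_1)$ inside
$\SL(A_1\oplus A_2\oplus A_3)$, where each $A_i$ has dimension $b$. An element
$z\in N$ normalises the abelian group $R=\Hom(A_3,A_1\oplus A_2)$, and $[z,R]$
is a block of size $\rk z\times b$. If $\rk z>b/2$, then Lemma~\ref{comm} and
Theorem~\ref{block} give $|r_V(z)|^2\leq Q^{-cjn}$, and so
$|r_M(z)|\leq Q^{-cn^2}$. The remaining elements form a proportion at most
$4Q^{-b^2/4}$ of $N$. Since $\dim M_\xi/\dim M$ is at most the average of
$|r_M|$ over $N$, we obtain (a).

There are at most $Q^{2bR}$ matrices of rank at most $R$, so (a) implies (b).
For (c), let $N'\leq N$ be defined by a random $t$-dimensional subspace of
$A_1$. A weight of rank $R$ is trivial on $N'$ with probability at most
$Q^{-tR}$. By (b), we get
$\delta_M(N')\leq Q^{-\gamma n^2/2}+Q^{-\gamma tn/4}$.
\end{proof}

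\begin{prop} \label{ratio} We have $|r_M(g)|\leq Q^{-cn\supp(g)}$ for every
$\ell$-regular $g\in G$.
\end{prop}

\begin{proof} Let $s=\supp(g)$; we may assume that $s\geq 1$. In the linear
case, we regard every subspace as totally singular. For a $g$-stable totally
singular subspace $A$, put $E_0=A^\perp/A$, or $E_0=E/A$ in the linear case.
We distinguish three cases.

{\em Case 1: there is such a subspace $A$, of dimension $a$ with
$n/80\leq a\leq n/40$, such that $g-\lambda$ has rank at least $s/2$ on $E_0$
for every eigenvalue $\lambda$ of $g$ on $A$.} Let $R$ be the unipotent radical
of the stabiliser of $A$. For $u\in R$, let $\bar{u}\in\Hom(E_0,A)$ be the map
induced by $u-1$. If $x\in R$ is uniformly distributed, then
$\overline{[g,x]}$ is uniformly distributed on a subspace of $\Hom(E_0,A)$.
Triangularising $g$ on $A$, we see that this subspace has dimension at least
$as/2$. Let $t=\min(b,\lceil as/8n\rceil)$, so that $t\geq cs$. There are at
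most $Q^{2(t-1)n}$ maps of rank less than $t$. Hence $\overline{[g,x]}$ has
rank at least $t$, except with probability at most $Q^{-as/4}$.

Let $u\in R$ with $\rk\bar{u}\geq t$. If $G$ is not linear, then
$x\mapsto[u,x]$ is a homomorphism $R\to Z(A)$. Its image contains the elements
$v\cdot y$ with $v\in\bar{u}(E_0)$ and $y\in A$, and therefore a block of size
$t\times b$. In the linear case, choose a subspace $D\supseteq A$ of
codimension $b$ on which $u-1$ has rank at least $t$. Then $u$ normalises
$R'=\Hom(E/D,D)$, and $[u,R']=\Hom(E/D,(u-1)D)$ again contains such a block.
In both cases, Lemmas~\ref{comm} and~\ref{spread}(c) give
$|r_M(u)|^2\leq Q^{-\gamma tn/8}$. Applying Lemma~\ref{comm} to $g$, we obtain
\[ |r_M(g)|^2\leq Q^{-as/4}+Q^{-\gamma tn/16}\leq Q^{-cns}.\]

Case~1 always applies if $s\leq n/10$. For then $g$ acts as a scalar on a
subspace of dimension at least $n-2s$ which has a $g$-stable complement, and
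which can be taken non-degenerate if $G$ is not linear. We choose $A$ inside
that subspace. If $s>n/10$, then the rank condition holds for every $A$ with
$a\leq n/40$, because passing to $E_0$ lowers ranks by at most $2a$. So we
assume from now on that $s>n/10$, and that there is no $g$-stable totally
singular subspace with dimension between $n/80$ and $n/40$.

{\em Case 2: $g$ acts irreducibly on a totally singular subspace $A$ of
dimension greater than $n/80$ and, in the linear case, of codimension at least
$n/80$.} Let $Z=Z(A)$, or $Z=\Hom(E/A,A)$ in the linear case. The elements of
$\mathrm{C}_Z(g)$ give $g$-equivariant linear maps from a quotient of $E$ to
the irreducible module $A$. So $|Z:[g,Z]|=|\mathrm{C}_Z(g)|\leq Q^n$. The group
$Z$ contains a block $N$ of size $b\times b$, and at most $Q^n$ weights of $N$
are trivial on $N\cap[g,Z]$. By Lemmas~\ref{comm} and~\ref{spread}(a), we have
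$|r_M(g)|^2\leq Q^{n-\gamma n^2}$.

{\em Case 3: the remaining elements.} We claim that there is a $g$-stable
decomposition $E=E_1\oplus E_2$, orthogonal if $G$ is not linear, with the
following properties. We have $\dim E_2\geq n/2$. The characteristic polynomial
of $g$ on $E_2$ is square-free and prime to that on $E_1$. In the symplectic
and orthogonal cases, it has no root $\pm 1$.

To see this, note that every composition factor of an $\F_Q[g]$-module is
isomorphic to a submodule. In the linear case, a composition series of $E$
must have a factor of dimension greater than $n/80$. Since we are not in
Case~2, this factor has codimension less than $n/80$, and we take it as $E_2$.
In the other cases, the same argument shows that a maximal $g$-stable totally
singular subspace $A$ has dimension less than $n/80$. There is no non-zero
$g$-stable totally singular subspace in $E_0$. Hence every irreducible factor
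$f$ of the characteristic polynomial on $E_0$ is self-dual and has
multiplicity one, except that $f=x\pm 1$ may have multiplicity two in the
orthogonal case. Indeed, a primary component on which $g$ is not semisimple
contains a non-zero $g$-stable totally singular subspace, as does a hermitian
space of dimension at least $2$ over the field $\F_Q[x]/(f)$. Let $E_2$ be the
sum of those primary components of $E$ which belong to self-dual polynomials
of multiplicity one, omitting $x\pm 1$. Then $\dim E_2\geq n-3\dim A-4$, and
the claim is proved.

Let $\bG_2\leq\bG$ be the simply connected classical group of $E_2$, and put
$G_2=\bG_2^F$. Let $g=g_sg_u$ be the Jordan decomposition. Then $g_u$ is trivial
on $E_2$, so it centralises $\bG_2$. Let $\bT$ be an $F$-stable maximal torus
containing $g_s$. It stabilises $E_2\otimes\overline{\F}_p$, so
$\bH=\bT\bG_2$ is connected reductive, and $g_s$ is regular in $\bH$.

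We estimate the length of the type $w$ of $\bT$ in $\bH$. Let $\kappa$ be the
number of irreducible factors of the characteristic polynomial of $g$ on $E_2$.
Then the twisted class of $w$ is given by a (signed) permutation with $\kappa$
cycles. We can reach this class from a twisted Coxeter element by multiplying
with $O(\kappa)$ reflections, which split or merge cycles or change signs.
Every reflection has length $O(n)$, so we may assume that $l(w)\leq Cn\kappa$.
At most $2\sqrt{n}$ monic irreducible polynomials have degree at most
$\frac12\log_Qn$. Hence $\kappa\leq 2\sqrt{n}+2n\log Q/\log n$, and
\[ B:=3^{l(w)}|W|^{3/2}\leq Q^{Cn^2/\log n}.\]

The group $K=\langle g_s\rangle G_2$ is normal in $\bH^F=\bT^FG_2$. Let $X$ be a
simple $kK$-module. By Clifford's theorem, there is a simple $k\bH^F$-module
whose restriction to $K$ is a direct sum of $\bT^F$-conjugates of $X$. All these
conjugates have the same Brauer character value at $g_s$. So
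Proposition~\ref{regss} gives $|\varphi_X(g_s)|\leq B$. Each eigenspace of $g_u$
on $M$ is a $kK$-module. Therefore
\[ |\varphi_M(g)|\leq\sum_X|\varphi_X(g_s)|\leq\sum_X\min(\dim X,B),\]
where $X$ runs over the composition factors of $M|_K$, with multiplicities.

Let $N\leq G_2$ be a block of size $b\times b$. By Lemma~\ref{spread}(b), the
factors $X$ in which all weights of $N$ have rank at most $\gamma n/4$ have total
dimension at most $Q^{-\gamma n^2/2}\dim M$. Any other factor contains all
weights of some rank greater than $\gamma n/4$, and so has dimension at least
$Q^{cn^2}$. Consequently,
\[ |r_M(g)|\leq Q^{-\gamma n^2/2}+BQ^{-cn^2}\leq Q^{-cn^2}.\qedhere\]
\end{proof}

We now drop the assumption that $G$ has large rank.

\begin{thm} \label{main} There is an absolute constant $c>0$ with the following
property. Let $G=\bG^F$ be quasi-simple, where $\bG$ is simple and simply
connected over $\overline{\F}_p$ and $F$ is a Frobenius map. Let $\ell\neq p$ be
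a prime and $\varphi$ an irreducible $\ell$-Brauer character of $G$. Then
\[ |\varphi(g)|\leq\varphi(1)^{1-c\,\log|g^G|/\log|G|}\]
for every $\ell$-regular $g\in G$. If $G$ is a classical group with natural
module of dimension $n$, then we also have
$|\varphi(g)|\leq\varphi(1)^{1-c\supp(g)/n}$.
\end{thm}

\begin{proof} We may assume that $g$ is not central and that
$\varphi=\varphi_V$ is not trivial. Suppose first that $G$ is classical and
that $n$ is large enough for the above results to apply. Let $s=\supp(g)$.
Since $e\leq 2n/j$, Proposition~\ref{ratio} gives
\[ |r_V(g)|=|r_M(g)|^{1/e}\leq Q^{-cjs}=\varphi(1)^{-cs/n}.\]
If $s<n/2$, then $g$ differs from a scalar by a matrix of rank $s$ over $\F_Q$,
so $|g^G|\leq 2Q^{2ns}$. The same bound is trivial if $s\geq n/2$. As
$|G|\geq Q^{n^2/5}$, we have $\log|g^G|/\log|G|\leq Cs/n$. This proves both
inequalities.

The remaining groups have bounded rank, and it suffices to show that
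$|r_V(g)|\leq\varphi(1)^{-c}$. Since $\varphi(1)\leq q^C$, this follows from
Corollary~\ref{bounded} when $q$ is large. We are left with finitely many
groups, and each has only finitely many Brauer characters as $\ell$ varies. For
each of these we have $|r_V(g)|<1$, because a non-central element of a
quasi-simple group does not act as a scalar on a non-trivial simple module.
\end{proof}

The theorem passes at once to the central quotients of $G$. We have made no
attempt to determine the best value of $c$.

\begin{cor}[Modular McKay graphs] \label{mckay} There is an absolute constant
$C$ with the following property. Let $S=G/\mathrm{Z}(G)$, with $G$ as in
Theorem~\ref{main}, and let $V$ be a non-trivial simple $kS$-module. If
$e\geq C\log|S|/\log\dim V$, then, for all simple $kS$-modules $X$ and $Y$, the
module $Y$ is a composition factor of $X\otimes V^{\otimes e}$.
\end{cor}

\begin{proof} Let $\Phi$ be the character of the projective cover of $Y$. The
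multiplicity in question is
\[ \frac{1}{|S|}\sum_g\overline{\Phi(g)}\,\varphi_X(g)\,\varphi_V(g)^e\geq
\frac{\Phi(1)\varphi_X(1)\varphi_V(1)^e}{|S|}
\Bigl(1-\sum_{g\neq 1}|r_V(g)|^e\Bigr),\]
where $g$ runs over the $\ell$-regular elements of $S$. By Theorem~\ref{main},
we have $|r_V(g)|^e\leq|g^S|^{-t}$, where $t$ can be made as large as we wish by
the choice of $C$. Let $r$ be the rank of $\bG$. The group $S$ has at most
$28q^r$ conjugacy classes by \cite{FG}, and each non-trivial class has at least
$q^{cr}$ elements by \cite{LS}. So the inner sum is less than $1$ as soon as $t$
exceeds an absolute constant.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{99}

\bibitem{BZ} I.~N.~Bernstein and A.~V.~Zelevinsky, Induced representations of
reductive $p$-adic groups, I, Ann. Sci. \'Ecole Norm. Sup. {\bf 10} (1977),
441--472.

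\bibitem{BLST} R.~Bezrukavnikov, M.~W.~Liebeck, A.~Shalev and P.~H.~Tiep,
Character bounds for finite groups of Lie type, Acta Math. {\bf 221} (2018),
1--57.

\bibitem{BY} R.~Bezrukavnikov and Z.~Yun, On Koszul duality for Kac--Moody
groups, Represent. Theory {\bf 17} (2013), 1--98.

\bibitem{BDK} J.~Brundan, R.~Dipper and A.~Kleshchev, Quantum linear groups and
representations of $\GL_n(\F_q)$, Mem. Amer. Math. Soc. {\bf 149} (2001),
no.~706.

\bibitem{DL} P.~Deligne and G.~Lusztig, Representations of reductive groups over
finite fields, Ann. of Math. {\bf 103} (1976), 103--161.

\bibitem{Et1} A.~Eteve, Free monodromic Hecke categories and their categorical
traces, arXiv:2412.01660.

\bibitem{Et2} A.~Eteve, Tilting representations of finite groups of Lie type,
arXiv:2412.13326.

\bibitem{FG} J.~Fulman and R.~M.~Guralnick, Bounds on the number and sizes of
conjugacy classes in finite Chevalley groups with applications to derangements,
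Trans. Amer. Math. Soc. {\bf 364} (2012), 3023--3070.

\bibitem{GH} M.~Geck and D.~H\'ezard, On the unipotent support of character
sheaves, Osaka J. Math. {\bf 45} (2008), 819--831.

\bibitem{Gl} D.~Gluck, Sharper character value estimates for groups of Lie type,
J. Algebra {\bf 174} (1995), 229--266.

\bibitem{Go} V.~Gouttard, Perverse monodromic sheaves, Ph.D. thesis,
Universit\'e Clermont Auvergne, 2021.

\bibitem{GLT1} R.~M.~Guralnick, M.~Larsen and P.~H.~Tiep, Character levels and
character bounds, Forum Math. Pi {\bf 8} (2020), e2.

\bibitem{GLT2} R.~M.~Guralnick, M.~Larsen and P.~H.~Tiep, Character levels and
character bounds for finite classical groups, Invent. Math. {\bf 235} (2024),
151--210.

\bibitem{GT} R.~M.~Guralnick and P.~H.~Tiep, First cohomology groups of
Chevalley groups in cross characteristic, Ann. of Math. {\bf 174} (2011),
543--559.

\bibitem{GuHo} S.~Gurevich and R.~Howe, Harmonic analysis on $\GL(n)$ over
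finite fields, arXiv:2105.12369.

\bibitem{HM} R.~Howe and C.~C.~Moore, Asymptotic properties of unitary
representations, J. Funct. Anal. {\bf 32} (1979), 72--96.

\bibitem{Ka} N.~Kawanaka, Generalized Gelfand--Graev representations and Ennola
duality, Adv. Stud. Pure Math. {\bf 6} (1985), 175--206.

\bibitem{LS} V.~Landazuri and G.~M.~Seitz, On the minimal degrees of projective
representations of the finite Chevalley groups, J. Algebra {\bf 32} (1974),
418--443.

\bibitem{LT} M.~Larsen and P.~H.~Tiep, Uniform character bounds for finite
classical groups, Ann. of Math. {\bf 200} (2024), 1--70.

\bibitem{LST} M.~W.~Liebeck, A.~Shalev and P.~H.~Tiep, On the diameters of McKay
graphs for finite simple groups, Israel J. Math. {\bf 241} (2021), 449--464.

\bibitem{Ti} P.~H.~Tiep, Representations of finite groups and applications,
Proc. International Congress of Mathematicians (Rio de Janeiro, 2018), Vol.~II,
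223--248.

\bibitem{Zhu} X.~Zhu, Tame categorical local Langlands correspondence,
arXiv:2504.07482.

\end{thebibliography}

\end{document}
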